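# The jump process condition and the geometry of geodesics in heavy-tailed last-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar corner growth model with i.i.d. continuous weights that have more than two moments and an upper tail at least as heavy as $r^{-\alpha}$ for some $\alpha<3$. We prove that the Busemann process changes only by isolated jumps. This is the jump process condition of Janjigian, Rassoul-Agha and Seppäläinen, previously verified only in exactly solvable models. With no hypothesis on the limit shape, we identify all semi-infinite geodesics, determine which of them coalesce, and rule out nontrivial bi-infinite geodesics. The proofs rest on the fact that all long geodesics in a box pass through a small set of very large weights.

## 1. Introduction

### 1.1. Geodesics in random growth

In the corner growth model, independent weights sit on the sites of $\mathbb Z^2$. A geodesic is an up-right path that collects the largest possible weight between its endpoints. The study of semi-infinite geodesics goes back to Newman [New95] and to Licea and Newman [LN96]. Their methods, and later ones based on Busemann functions [DH14, GRS17], give uniqueness and coalescence in a fixed direction, on an event that depends on the direction. Both properties fail in the random directions of competition interfaces [FP05, GRS17]. Fixed-direction results therefore do not describe all the geodesics of a single environment.

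### 1.2. The jump process condition

Janjigian, Rassoul-Agha and Seppäläinen [JRS23] obtained such a description by viewing the Busemann functions as a process indexed by direction. Their main theorem, a complete characterization of uniqueness and coalescence, holds for exponential weights. It uses three inputs from exact solvability:

- regularity of the shape function;
- the absence of three geodesics with a common root and direction [Cou11];
- the *jump process condition*, which says that the Busemann process changes only by isolated jumps [FS20].

The third input is equivalent to coalescence in all directions simultaneously. Proving it for any model that is not exactly solvable is Problem 3 in [JRS23, Section 6].

The first two inputs were recently established for general weights whose positive part has more than four moments. Differentiability of the shape function is proved in [JRS26a], following the first-passage argument of [OAI26b]. The absence of three geodesics is proved in [JRS26b]. The latter paper, dated December 2026, records that the jump condition remains open in non-solvable settings.

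Bi-infinite geodesics have been excluded for exponential weights [BHS22, BBS20] and in planar first-passage percolation [OAI26a]. A version for the corner growth model is announced in [JRS26a].

### 1.3. Results

We prove the jump process condition for every continuous weight distribution with more than two moments whose upper tail is at least $r^{-\alpha}$ for some $\alpha<3$. Pareto distributions of index between 2 and 3 are examples. These distributions are dense in total variation among those considered in [JRS23], because one can mix in an arbitrarily small Pareto component. For these weights the following hold on one event of full probability.

1. The jumps of the Busemann process are isolated.
2. Every nontrivial semi-infinite geodesic is a left or a right Busemann geodesic.
3. In every direction, the left Busemann geodesics coalesce into a tree, and so do the right ones.
4. The two trees differ exactly in the directions of competition interfaces. These are also the discontinuities of the Busemann process.
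5. There are no nontrivial bi-infinite geodesics.

The scope has two limits. First, the jump condition remains open for lighter tails, and our class of weights is disjoint from that of [JRS26a, JRS26b]. Second, we do not prove differentiability or strict concavity of the shape function. Statements 1–5 need neither property. The shape function matters only when the label of a Busemann geodesic is translated into an asymptotic direction, as in Theorem 3.3.

### 1.4. Heavy sites

We show that all macroscopic geodesics in a box of side $N$ visit a common set of $O(N^{1-\theta})$ sites with very large weights, where $\theta>1/2$. A geodesic is determined by its endpoints, so only $O(N^{2-2\theta})=o(N)$ geodesics join these sites. Averaging over $N$ translates then gives polynomial bounds on the probability of late coalescence, for all directions at once.

The influence of single large weights on optimal paths was established for infinite variance in [HM07] and predicted for tail index below 5 in [BBP07]. Counting long geodesic segments and then averaging over translates is an idea from [BHS22]. A different mechanism that forces nearby geodesics to meet appears in [DEP24].

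For statement 2 we use the discrete Jacobian and Green's formula introduced in [JRS26b]. The argument there assumes differentiability. We add an argument that covers corners of the shape function.

### 1.5. Organization of the paper

Section 2 collects known results. Section 3 states the theorems and Section 4 lists open problems. The proofs occupy Sections 5–7, with one auxiliary lemma in Appendix A.

### 1.6. Setting and notation

Throughout, the weights $\{\omega_x\}_{x\in\mathbb Z^2}$ satisfy

$$\text{the }\omega_x\text{ are i.i.d. with a continuous law, and }\ \mathbb E|\omega_0|^p<\infty\ \text{ for some }p>2,\tag{1.1}$$

$$\text{there is }\alpha<3\text{ such that }\ \mathbb P(\omega_0>r)\ge r^{-\alpha}\ \text{ for all large }r.\tag{1.2}$$

Assumption (1.1) is the standing assumption of [JRS23]. It forces $\alpha>2$.

Put $\mathbf 1=e_1+e_2$, $\hat e=e_1-e_2$ and $\Lambda_N=[-N,N]^2\cap\mathbb Z^2$. Inequalities between vectors are coordinatewise. The *level* of $x$ is $\ell(x)=x\cdot\mathbf 1$, and up-right paths are indexed by level.

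For points on the same level, $x\preceq y$ means $x\cdot e_1\le y\cdot e_1$. For paths, $\pi\preceq\pi'$ means that this holds on every common level. The set of directions is the segment $\mathcal U=[e_2,e_1]$, ordered in the same way, with relative interior $\operatorname{ri}\mathcal U$. The symbol $\square$ stands for a sign.

The constant $\delta>0$ depends only on the weight distribution. The constant $C$ may also depend on fixed parameters such as $\varepsilon$. Both may change from line to line.

## 2. Preliminaries on last-passage percolation

### 2.1. Geodesics and the shape function

The weight $W(\pi)$ of a finite up-right path is the sum of $\omega$ over its sites, excluding the last. For $x\le y$, let $G(x,y)$ be the maximal weight of a path from $x$ to $y$. Almost surely every maximizer is unique, and we denote it by $\gamma^{x,y}$. Thus two geodesics that meet twice agree in between. In particular, geodesics with a common start or a common end are ordered.

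An infinite path is a geodesic if all its finite segments are. It is *trivial* if it is a horizontal or vertical line or half-line. Two semi-infinite paths *coalesce* if they eventually agree. A path $\pi$ is *$A$-directed* if all limit points of $\pi_n/n$ lie in $A$.

By [Mar04], almost surely $G(0,x)=g(x)+o(|x|)$ for a concave, homogeneous shape function $g$. Let $\nabla g(\xi\pm)$ be its one-sided gradients at $\xi\in\operatorname{ri}\mathcal U$. They satisfy $\nabla g(\xi\pm)\cdot\xi=g(\xi)$. Let $\mathcal D$ be the set of directions at which $g$ is differentiable. Its complement is countable.

Let $\mathcal U_{\xi\pm}$ be the set of $\zeta\in\mathcal U$ with $g(\zeta)=\nabla g(\xi\pm)\cdot\zeta$, and put $\mathcal U_\xi=\mathcal U_{\xi-}\cup\mathcal U_{\xi+}=[\underline\xi,\overline\xi]$. By [Mar04, Theorem 2.4], this segment lies in $\operatorname{ri}\mathcal U$.

Call $\xi$ *regular* if $\mathcal U_\xi=\{\xi\}$ or $\mathcal U_\xi\subset\mathcal D$. The only directions that are not regular are those on a linear segment of $g$ that ends in a corner.

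### 2.2. The Busemann process

Under (1.1), a stationary extension of the probability space carries a process $B^{\xi\square}(x,y)$, indexed by $\xi\in\operatorname{ri}\mathcal U$ and $\square\in\{-,+\}$. We use the following properties from [JRS23, Section 2 and Theorems A.1 and A.4], which are based on [GRS17, JR20]. Apart from (B4), they hold almost surely for all directions at once.

**(B1)** Each $B^{\xi\square}$ is shift-covariant and is a cocycle: $B^{\xi\square}(x,y)+B^{\xi\square}(y,z)=B^{\xi\square}(x,z)$. It satisfies $\min_iB^{\xi\square}(x,x+e_i)=\omega_x$ and $\mathbb E B^{\xi\square}(0,x)=\nabla g(\xi\square)\cdot x$. If $\nabla g(\xi\square)=\nabla g(\zeta\square)$, then $B^{\xi\square}=B^{\zeta\square}$.

**(B2)** Let $\gamma^{x,\xi\square}$ be the path from $x$ that at each site $z$ takes the step minimizing $B^{\xi\square}(z,z+e_i)$. Ties go to $e_1$ for the sign $+$ and to $e_2$ for the sign $-$. This path is a $\mathcal U_{\xi\square}$-directed geodesic, and $G(x,z)=B^{\xi\square}(x,z)$ for each site $z$ on it.

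**(B3)** Order the labels by $\zeta-\prec\zeta+\prec\eta-$ for $\zeta\prec\eta$. In this order $B^{\xi\square}(x,x+e_1)$ is nonincreasing, $B^{\xi\square}(x,x+e_2)$ is nondecreasing, and $\gamma^{x,\xi\square}$ moves to the right. In the sense of finite segments, $\gamma^{x,\zeta\square}$ converges to $\gamma^{x,\xi-}$ as $\zeta\nearrow\xi$, to $\gamma^{x,\xi+}$ as $\zeta\searrow\xi$, and to $x+\mathbb Z_+e_i$ as $\zeta\to e_i$.

**(B4)** For each fixed $\xi$ and $\square$, almost surely the paths $\gamma^{x,\xi\square}$, $x\in\mathbb Z^2$, coalesce, and $B^{\xi\square}(0,x)=\nabla g(\xi\square)\cdot x+o(|x|)$ for $x\ge0$.

### 2.3. Exceptional directions

The *Busemann measure* $\mu_{x,y}$ is the Lebesgue–Stieltjes measure of $\xi\mapsto B^{\xi+}(x,y)$. Put $\mathcal V^\omega=\bigcup_{x,y}\operatorname{supp}\mu_{x,y}$. The *jump process condition* states that, almost surely, every point of every $\operatorname{supp}\mu_{x,y}$ is isolated.

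The *competition interface* from $x$ is the dual path that separates the sites $v$ for which $\gamma^{x,v}$ begins with $e_2$ from those for which it begins with $e_1$. Its direction $\xi_*(x)$ is defined as the point at which $\xi\mapsto B^{\xi\pm}(x+e_1,x+e_2)$ changes sign.

**Theorem 2.1** ([JRS23, Theorems 3.7–3.9]). *Assume (1.1) and the jump process condition. Almost surely, $\mathcal V^\omega=\{\xi_*(x):x\in\mathbb Z^2\}$. If $\xi\notin\mathcal V^\omega$, then $\gamma^{x,\xi-}=\gamma^{x,\xi+}$ for every $x$. If $\xi\in\mathcal V^\omega$, then $\gamma^{x,\xi-}\ne\gamma^{x,\xi+}$ for every $x$.*

## 3. Busemann measures and the full set of geodesics

All results in this section assume (1.1) and (1.2). The first is the main theorem.

**Theorem 3.1.** *Almost surely, for all $x,y\in\mathbb Z^2$ and all $\zeta\prec\eta$ in $\operatorname{ri}\mathcal U$, there is a finite level $T$ with the following property. For every $\xi\in[\zeta,\eta]$ and both signs, $\gamma^{x,\xi\square}$ and $\gamma^{y,\xi\square}$ coalesce at or before level $T$.*

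*Moreover, $\operatorname{supp}\mu_{x,y}\cap[\zeta,\eta]$ is finite. In particular, the jump process condition holds.*

The next theorem accounts for every semi-infinite geodesic.

**Theorem 3.2.** *The following hold almost surely.*

*(a) The semi-infinite geodesics from any site $x$ are exactly the two half-lines and the paths $\gamma^{x,\xi\square}$, for $\xi\in\operatorname{ri}\mathcal U$ and $\square\in\{-,+\}$.*

*(b) $\mathcal V^\omega=\{\xi:B^{\xi-}\ne B^{\xi+}\}=\{\xi_*(x):x\in\mathbb Z^2\}$.*

*(c) If $\xi\notin\mathcal V^\omega$, the paths $\gamma^{x,\xi-}=\gamma^{x,\xi+}$, $x\in\mathbb Z^2$, form one coalescing tree. If $\xi\in\mathcal V^\omega$, the $\xi-$ paths and the $\xi+$ paths form two coalescing trees, and the two paths from any site eventually separate.*

In regular directions the classification can be read from asymptotic directions. It also determines the limits of finite geodesics.

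**Theorem 3.3.** *Almost surely, the following hold for every regular $\xi$ and every site $x$.*

*(a) The only $\mathcal U_\xi$-directed geodesics from $x$ are $\gamma^{x,\xi-}$ and $\gamma^{x,\xi+}$.*

*(b) Let $\ell(v_n)=n$, and suppose all limit points of $v_n/n$ lie in $\mathcal U_\xi$. If $\xi\notin\mathcal V^\omega$, then $\gamma^{x,v_n}\to\gamma^{x,\xi\pm}$. If $\xi\in\mathcal V^\omega$, let $z$ be the site where $\gamma^{x,\xi-}$ and $\gamma^{x,\xi+}$ separate. Then $\gamma^{x,v_n}$ converges to $\gamma^{x,\xi-}$ (respectively $\gamma^{x,\xi+}$) if and only if $v_n$ is eventually to the left (respectively right) of the competition interface from $z$.*

Bi-infinite geodesics are excluded with a polynomial rate.

**Theorem 3.4.** *For $\varepsilon>0$, let $D_n$ be the event that $0\in\gamma^{u,v}$ for some $u\le-\varepsilon n\mathbf 1$ on level $-n$ and some $v\ge\varepsilon n\mathbf 1$ on level $n$. Then $\mathbb P(D_n)\le Cn^{-\delta}$. Almost surely, every bi-infinite geodesic is trivial.*

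Theorems 3.1 and 3.4 verify the two hypotheses under which [JRS23, Sections 4.2–4.3] gives its sharpest description of the webs of instability. For our weights it follows that, for each $\xi\in\mathcal V^\omega$, any two $\xi$-instability points have a common ancestor and a common descendant. The web has infinitely many branch points and coalescence points, and the islands it encloses are finite.

## 4. Open problems

1. Prove the jump process condition without (1.2). The threshold $\alpha=3$ is where our bound on the number of pairs of heavy sites reaches the side length of the box.
2. Prove differentiability and strict concavity of $g$ under (1.1) and (1.2). Either property would make every direction regular.
3. Find the tail exponent of the level $T$ in Theorem 3.1.

## 5. Heavy sites: proofs

A *turn* of a path is a site at which it changes direction. We first show that geodesics turn often. This leaves room for short detours.

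**Lemma 5.1.** *For each $\varepsilon>0$ there is $\kappa>0$ such that the following holds with probability at least $1-CN^{-\delta}$. Every geodesic $\gamma^{u,v}$ with $u,v\in\Lambda_N$ and $v-u\ge\varepsilon N\mathbf 1$ has at least $\kappa N$ turns.*

*Proof.* Put $m=\mathbb E\omega_0$, $c=\mathbb E[\omega_{e_1}\vee\omega_{e_2}]-m>0$ and $\beta=c\varepsilon/7$.

*Lower bound on passage times.* Starting from $u$, cross $\lceil\varepsilon N\rceil$ consecutive unit squares along a diagonal, passing through the better corner of each. Then reach $v$ by one horizontal and one vertical segment. The weight of this path is a sum of three pieces, each a sum of i.i.d. variables along a line. On the diagonal the summands are $\omega_x+\omega_{x+e_1}\vee\omega_{x+e_2}$, with mean $2m+c$.

Fix a horizontal, vertical or diagonal line. By the inequalities of Doob and Marcinkiewicz–Zygmund, the probability that the sum over some segment of this line in $\Lambda_N$ deviates from its mean by more than $\beta N$ is at most $CN^{-p/2}$. There are $O(N)$ such lines. So, outside an event of probability $CN^{1-p/2}$, all the pairs $u,v$ in the statement satisfy

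$$G(u,v)\ge m\,\ell(v-u)+c\varepsilon N-3\beta N=m\,\ell(v-u)+4\beta N.\tag{5.1}$$

*Upper bound for paths with few turns.* Take $M$ as in Lemma A.1 for this $\beta$, large enough that also $4\,\mathbb E(|\omega_0|-M)^+\le\beta$. Put $\bar\omega_x=(\omega_x\vee(-M))\wedge M$. A path in $\Lambda_N$ has at most $4N$ steps. By Hoeffding's inequality, its $\bar\omega$-weight exceeds its mean by more than $\beta N$ with probability at most $e^{-\beta^2N/(8M^2)}$.

A path is determined by its starting point, first step, length and turns. Hence at most $CN^3\sum_{j\le\kappa N}\binom{4N}{j}$ paths in $\Lambda_N$ have fewer than $\kappa N$ turns. For small $\kappa$ and large $N$, this is at most $e^{\beta^2N/(16M^2)}$.

Take a union bound and apply Lemma A.1. With probability at least $1-CN^{-\delta}$, every such path $\pi$ from $u$ to $v$ satisfies $W(\pi)\le m\,\ell(v-u)+3\beta N$. By (5.1), it is not one of the geodesics in the statement. ∎

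Since $2<\alpha<3$, we can fix $\theta$ with

$$\tfrac12<\theta<\tfrac1{\alpha-1}<1.$$

For $N\ge2$, choose $R_N$ with $\mathbb P(\omega_0>R_N)=N^{-1-\theta}$. The set of *heavy sites* is

$$H_N=\{x\in\Lambda_N:\omega_x>R_N\}.$$

Let $\mathcal G_{N,\varepsilon}$ be the event that $|H_N|\le18N^{1-\theta}$ and that every geodesic $\gamma^{u,v}$ with $u,v\in\Lambda_N$ and $v-u\ge\varepsilon N\mathbf 1$ visits $H_N$.

**Proposition 5.2.** *For each $\varepsilon>0$, $\mathbb P(\mathcal G_{N,\varepsilon})\ge1-CN^{-\delta}$.*

*Proof.* The variable $|H_N|$ is binomial with mean at most $9N^{1-\theta}$, so Chebyshev's inequality gives the bound on its size.

Let $N$ be large. By (1.2), $R_N\ge N^{(1+\theta)/\alpha}$. The choice of $\theta$ gives $\theta<(1+\theta)/\alpha<1$. Fix $\rho$ strictly between $\theta$ and $(1+\theta)/\alpha$, and put $r=\lfloor N^\rho\rfloor$. Then $r=o(R_N)$ and $r=o(N)$.

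**Step 1: removing the heavy sites.** Construct the weights in $\Lambda_N$ as follows. Let $\tilde\omega$ be i.i.d. with the law of $\omega_0$ conditioned on $\omega_0\le R_N$. Independently, mark each site with probability $N^{-1-\theta}$. At marked sites let $\omega$ be an independent sample conditioned to exceed $R_N$. At all other sites let $\omega=\tilde\omega$.

Then $\omega$ has the correct law, $\omega\ge\tilde\omega$, and $H_N$ is independent of $\tilde\omega$. Write $\tilde\gamma^{u,v}$ for the almost surely unique geodesic of $\tilde\omega$. Passing from $\omega$ to $\tilde\omega$ raises no path weight and preserves the weight of any path that avoids $H_N$. Therefore

$$\gamma^{u,v}\cap H_N=\varnothing\quad\Longrightarrow\quad\gamma^{u,v}=\tilde\gamma^{u,v}.\tag{5.2}$$

Since $\mathbb E|\tilde\omega_0|^p\le2\,\mathbb E|\omega_0|^p$, Lemma A.1 gives a constant $C_0$ such that, with probability at least $1-CN^{-\delta}$,

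$$\sum_{x\in\pi}|\tilde\omega_x|\le C_0N\quad\text{for every up-right path }\pi\text{ in }\Lambda_N.\tag{5.3}$$

**Step 2: sites within reach of a geodesic.** Take $\kappa$ from Lemma 5.1. Cut $\tilde\gamma^{u,v}$ into consecutive blocks of $r$ steps, discarding a remainder shorter than $r$. Consider a block from $a$ to $b$.

- Call it *wide* if $b-a\ge(\kappa r/16)\mathbf 1$.
- Call it *light* if every up-right path from $a$ to $b$ has $|\tilde\omega|$-weight at most $R_N/2$.

Let $V^{u,v}$ be the union of the sets $\{z:a\le z\le b,\ z\ne b\}$ over all blocks that are both wide and light. These sets are disjoint, and $V^{u,v}$ is a function of $\tilde\omega$.

Suppose that (5.3) holds and that $\tilde\gamma^{u,v}$ has at least $\kappa N$ turns. There are at most $4N/r$ blocks, and a block that is not wide has fewer than $\kappa r/8$ turns in its interior. So the number $w$ of wide blocks satisfies

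$$\kappa N\le wr+\frac{4N}{r}\Bigl(\frac{\kappa r}{8}+1\Bigr)+r+1.$$

Hence $w\ge\kappa N/(3r)$ for large $N$.

In each block that is not light, replace $\tilde\gamma^{u,v}$ by a path of $|\tilde\omega|$-weight greater than $R_N/2$. The result is a single up-right path. By (5.3), there are at most $2C_0N/R_N=o(N/r)$ such blocks. Thus at least $\kappa N/(4r)$ blocks are wide and light, and

$$|V^{u,v}|\ge\kappa^3Nr/1024.\tag{5.4}$$

**Step 3: a heavy site within reach.** By independence, the probability that some pair $u\le v$ in $\Lambda_N$ satisfies both (5.4) and $V^{u,v}\cap H_N=\varnothing$ is at most

$$(2N+1)^4\exp\bigl(-\kappa^3rN^{-\theta}/1024\bigr).$$

This is smaller than any power of $N$, because $\rho>\theta$. Work outside this event, and assume (5.3) and the conclusion of Lemma 5.1.

Suppose that $v-u\ge\varepsilon N\mathbf 1$ and that $\gamma^{u,v}$ avoids $H_N$. By (5.2) it equals $\tilde\gamma^{u,v}$, which therefore has at least $\kappa N$ turns. So (5.4) holds. Hence some light block, from $a$ to $b$, has a heavy site $z\ne b$ with $a\le z\le b$.

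Any path from $a$ to $b$ through $z$ has $\omega$-weight greater than $R_N-R_N/2=R_N/2$. The block of $\gamma^{u,v}$ has $\omega$-weight at most $R_N/2$, since $\omega=\tilde\omega$ on it. This contradicts the optimality of $\gamma^{u,v}$. ∎

## 6. Coalescence and Busemann measures: proofs

### 6.1. Geodesics from neighboring sites

**Lemma 6.1.** *The following hold almost surely.*

*(a) Every nontrivial semi-infinite geodesic $\pi$ from $x$ satisfies $\gamma^{x,\zeta-}\preceq\pi\preceq\gamma^{x,\eta+}$ for some $\zeta\prec\eta$ in $\operatorname{ri}\mathcal U$.*

*(b) Given $x$ and $\zeta\prec\eta$, there are $\varepsilon>0$ and $j_0<\infty$ such that every path $\pi$ between $\gamma^{x,\zeta-}$ and $\gamma^{x,\eta+}$ satisfies $\pi_{\ell(x)+j}-x\ge\varepsilon j\mathbf 1$ for all $j\ge j_0$.*

*Proof.* A nontrivial $\pi$ takes an $e_2$ step at some point. By (B3), for $\eta$ close to $e_1$ the path $\gamma^{x,\eta+}$ takes only $e_1$ steps up to and including that time. It therefore separates from $\pi$ to the right and never meets $\pi$ again. The other bound in (a) is symmetric.

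Part (b) holds because the two bounding paths are directed into compact subsets of $\operatorname{ri}\mathcal U$. ∎

Fix $\varepsilon\in(0,1/2)$ and put

$$K=\lceil4/\varepsilon\rceil,\qquad N=(K+1)n,\qquad\varepsilon'=\varepsilon/(K+1).$$

For $x$ on level $0$, let $A_n(x)$ be the event that there are $y\in\{x\pm\hat e\}$ and a site $b\ge x\vee y$ such that

1. $\omega_b>R_N$ and $n\le\ell(b)\le Kn$;
2. $\gamma^{x,b}_n-x\ge\varepsilon n\mathbf 1$;
3. $\gamma^{x,b}$ and $\gamma^{y,b}$ have no common site on levels $0,\dots,n$.

**Lemma 6.2.** $\mathbb P(A_n(0))\le Cn^{-\delta}$.

*Proof.* Put $x_i=i\hat e$ for $0\le i<n$, and work on the event $\mathcal G_{N,\varepsilon'}$. Any site $b$ that witnesses $A_n(x_i)$ belongs to $H_N$.

Fix $b\in H_N$. Let $I$ be the set of indices $i$ for which $A_n(x_i)$ is witnessed by $b$ and $y=x_i+\hat e$. If $i<j$ belong to $I$, then on levels $0,\dots,n$ we have

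$$\gamma^{x_i,b}\prec\gamma^{x_{i+1},b}\preceq\gamma^{x_j,b}.$$

So the initial $n$-step segments of the paths $\gamma^{x_i,b}$, $i\in I$, are disjoint. By condition 2 and the definition of $\mathcal G_{N,\varepsilon'}$, each of them visits $H_N$. Hence $|I|\le|H_N|$. The same bound holds with $y=x_i-\hat e$.

Thus at most $2|H_N|^2\le Cn^{2-2\theta}$ of the events $A_n(x_i)$ occur. They all have the same probability, so

$$\mathbb P(A_n(0))\le Cn^{1-2\theta}+\mathbb P(\mathcal G_{N,\varepsilon'}^c).$$

Since $\theta>1/2$, Proposition 5.2 completes the proof. ∎

**Proposition 6.3.** *Almost surely, for every $x$, every $y\in\{x\pm\hat e\}$ and all $\zeta\prec\eta$, there is a level $T$ with the following property. For each semi-infinite geodesic $\pi$ from $x$ with $\gamma^{x,\zeta-}\preceq\pi\preceq\gamma^{x,\eta+}$, some semi-infinite geodesic from $y$ coalesces with $\pi$ at or before level $T$.*

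*Proof.* By translation, take $x=0$. By the Borel–Cantelli lemma, almost surely the following holds for every rational $\varepsilon\in(0,1/2)$: for all large $n\in\{2^k:k\ge1\}$, the event $\mathcal G_{N,\varepsilon'}$ occurs and $A_n(0)$ fails.

Take a rational $\varepsilon<1/2$ and $j_0$ from Lemma 6.1(b). Let $T\ge j_0\vee\varepsilon^{-1}$ be a power of two such that the statement above holds for all powers of two $n\ge T$. This $T$ does not depend on $\pi$.

For such $n$ we have $\pi_{Kn}-\pi_{2n}\ge(\varepsilon K-2)n\mathbf 1\ge2n\mathbf 1$. So $\pi$ visits a site $b\in H_N$ with $2n\le\ell(b)\le Kn$. This site satisfies $b\ge\mathbf 1$ and conditions 1 and 2.

Because $A_n(0)$ fails, $\gamma^{y,b}$ meets $\pi$ at or before level $n$. It then follows $\pi$ until it reaches $b$. In particular,

$$\gamma^{y,\pi_{2n}}\ \text{ passes through }\ \pi_n.$$

Apply this with $n=T,2T,4T,\dots$. By induction, $\gamma^{y,\pi_{2^kT}}$ passes through $\pi_T$ for every $k$. Therefore $\gamma^{y,\pi_T}$, continued along $\pi$, is a semi-infinite geodesic. ∎

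**Corollary 6.4.** *Almost surely, for every nontrivial semi-infinite geodesic $\pi$ and every site $y$, exactly one semi-infinite geodesic from $y$ coalesces with $\pi$.*

*Proof.* Uniqueness follows from the uniqueness of finite geodesics. For existence, note that by Lemma 6.1 the tails of $\pi$ are nontrivial, and so is every path that coalesces with $\pi$. Let $x$ be the root of $\pi$.

If $\ell(y)\ge\ell(x)$, start from the tail of $\pi$ at level $\ell(y)$. Apply Lemma 6.1(a) and Proposition 6.3 repeatedly along that level until $y$ is reached.

If $\ell(y)<\ell(x)$, only finitely many sites $z\ge y$ lie on level $\ell(x)$. By the previous case, there is a level $T$ such that $\gamma^{z,\pi_n}$ passes through $\pi_T$ for all these $z$ and all $n\ge T$. The same is then true of $\gamma^{y,\pi_n}$. So $\gamma^{y,\pi_T}$ continued along $\pi$ is a geodesic. ∎

### 6.2. The jump condition and bi-infinite geodesics

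*Proof of Theorem 3.1.* Suppose first that $y=x\pm\hat e$. Choose $\zeta'\prec\zeta$ and $\eta'\succ\eta$, and let $T$ be the level given by Proposition 6.3 for $\zeta',\eta'$.

Fix a countable dense set $\mathcal U_0$ of directions. For $\xi\in\mathcal U_0\cap[\zeta',\eta']$, the paths $\gamma^{x,\xi+}$ and $\gamma^{y,\xi+}$ coalesce by (B4). By Proposition 6.3 and the uniqueness in Corollary 6.4, they agree at level $T$. Taking one-sided limits with (B3) gives

$$\gamma^{x,\xi\square}_T=\gamma^{y,\xi\square}_T\quad\text{for all }\xi\in[\zeta,\eta]\text{ and both signs.}$$

Both paths follow the same local rule, so they agree from level $T$ on.

Now take general $x,y$ with $\ell(x)\le\ell(y)$. The path $\gamma^{x,\xi\square}$ crosses level $\ell(y)$ at one of finitely many sites. Each of these is linked to $y$ by finitely many steps $\pm\hat e$. The maximum of the corresponding levels $T$ has the required property.

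By (B1) and (B2),

$$B^{\xi\square}(x,y)=G(x,z)-G(y,z),\qquad z=\gamma^{x,\xi\square}_T.$$

There are finitely many possible sites $z$, so $B^{\xi\square}(x,y)$ takes finitely many values for $\xi\in[\zeta,\eta]$. When $y=x+e_i$ this function is monotone, hence a step function with finitely many jumps. The cocycle property extends this to all $x,y$. As $\zeta$ and $\eta$ are arbitrary, $\operatorname{supp}\mu_{x,y}$ is finite on every compact set. ∎

*Proof of Theorem 3.4.* Put $N=2n$ and work on $\mathcal G_{N,\varepsilon/2}$. Suppose the translate of $D_n$ occurs at $x=i\hat e$, where $0\le i<n$. Then both halves of the witnessing geodesic visit $H_N$. So $x$ is the level-$0$ site of $\gamma^{a,b}$ for some $a,b\in H_N$. At most $|H_N|^2$ sites $x$ have this property, and therefore

$$\mathbb P(D_n)\le Cn^{1-2\theta}+\mathbb P(\mathcal G^c_{N,\varepsilon/2})\le Cn^{-\delta}.$$

Let $\pi$ be a nontrivial bi-infinite geodesic through $0$. Started far enough back, it is a nontrivial semi-infinite geodesic. Lemma 6.1 then gives $\pi_n\ge\varepsilon n\mathbf 1$ for some rational $\varepsilon>0$ and all large $n$.

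The reflected and reversed path is a geodesic for the weights $\{\omega_{-x}\}$, which have the same law. So, after decreasing $\varepsilon$, also $\pi_{-n}\le-\varepsilon n\mathbf 1$ for all large $n$. Hence $D_n$ occurs for all large $n$, which has probability zero. Translation and a countable union complete the proof. ∎

## 7. The full set of geodesics: proofs

### 7.1. Coalescence classes

Coalescence is an equivalence relation on nontrivial semi-infinite geodesics. By Corollary 6.4, each class $\mathcal C$ contains exactly one geodesic $\gamma^{x,\mathcal C}$ from each site $x$. Geodesics in distinct classes are eventually disjoint, so the classes are totally ordered from left to right. If $\mathcal C\preceq\mathcal C'$, then $\gamma^{x,\mathcal C}\preceq\gamma^{x,\mathcal C'}$ for every $x$.

Define

$$B^{\mathcal C}(x,y)=G(x,z)-G(y,z),$$

where $z$ is any common site of $\gamma^{x,\mathcal C}$ and $\gamma^{y,\mathcal C}$. This is a cocycle. By the uniqueness of finite geodesics,

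$$B^{\mathcal C}(x,x+e_i)\ge\omega_x,\ \text{ with equality exactly when }\gamma^{x,\mathcal C}\text{ begins with }e_i.\tag{7.1}$$

By Theorem 3.1, the paths $\gamma^{x,\xi\square}$ form a class $\mathcal C^{\xi\square}$. By (B2), its cocycle is $B^{\xi\square}$.

For $\mathcal C\preceq\mathcal C'$, put

$$\phi_{\mathcal C,\mathcal C'}(x)=B^{\mathcal C}(0,x)-B^{\mathcal C'}(0,x).$$

This function is nondecreasing in the direction $e_1$ and nonincreasing in the direction $e_2$. To see this, take $v=\gamma_n^{x,\mathcal C}$ and $v'=\gamma_n^{x,\mathcal C'}$ with $n$ large. The geodesics $\gamma^{x,v'}$ and $\gamma^{x+e_1,v}$ meet, and exchanging their tails gives

$$G(x,v)-G(x+e_1,v)\ge G(x,v')-G(x+e_1,v').$$

The argument for $e_2$ is symmetric.

Call a pair $(\phi,\psi)$ of functions with this monotonicity *compatible* if

$$\bigl(\phi(x)-\phi(x+e_2)\bigr)\bigl(\psi(x+e_1)-\psi(x)\bigr)=0\quad\text{for all }x.\tag{7.2}$$

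If $\mathcal C_1\preceq\mathcal C_2\preceq\mathcal C_3\preceq\mathcal C_4$, then $(\phi_{\mathcal C_1,\mathcal C_2},\phi_{\mathcal C_3,\mathcal C_4})$ is compatible. Indeed, if the first factor in (7.2) is positive, then $B^{\mathcal C_2}(x,x+e_2)>\omega_x$. By (7.1), $\gamma^{x,\mathcal C_2}$ begins with $e_1$. Then so do $\gamma^{x,\mathcal C_3}$ and $\gamma^{x,\mathcal C_4}$, and the second factor vanishes.

### 7.2. The discrete Jacobian

Following [JRS26b, Section 5], define

$$J_z(\phi,\psi)=\bigl(\phi(z)-\phi(z-e_1)\bigr)\bigl(\psi(z-e_2)-\psi(z)\bigr)\ge0.$$

For three classes $\mathcal C_1\prec\mathcal C_2\prec\mathcal C_3$, write $J_z(\mathcal C_1,\mathcal C_2,\mathcal C_3)=J_z(\phi_{\mathcal C_1,\mathcal C_2},\phi_{\mathcal C_2,\mathcal C_3})$. The three lemmas below adapt the Green's formula argument of that paper to an ordered family of classes.

For a finite up-right path $\sigma$, put

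$$V_\sigma(\phi)=\sum_i|\phi(\sigma_{i+1})-\phi(\sigma_i)|,\qquad I(\sigma)=\sum_i\bigl(\phi(\sigma_{i+1})-\phi(\sigma_i)\bigr)\psi(\sigma_i^*).$$

Here $\sigma_i^*$ is the right endpoint of the step from $\sigma_i$ to $\sigma_{i+1}$ if that step is horizontal, and its lower endpoint if it is vertical.

For paths $\sigma\preceq\tau$ with the same endpoints, let $S(\sigma,\tau)$ be the set of upper right corners of the unit squares that lie between them.

**Lemma 7.1.** *If $(\phi,\psi)$ is compatible, then*

$$\sum_{z\in S(\sigma,\tau)}J_z(\phi,\psi)=I(\tau)-I(\sigma)\le V_\sigma(\phi)V_\sigma(\psi)+V_\tau(\phi)V_\tau(\psi).$$

*Proof.* Consider one square, with corners $x$ and $z=x+\mathbf 1$. The value of $I$ on the route through $x+e_1$ minus its value on the route through $x+e_2$ equals $J_z(\phi,\psi)$ minus the product in (7.2). That product is zero. Moving from $\sigma$ to $\tau$ one square at a time gives the identity.

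Adding a constant to $\psi$ does not change $I(\tau)-I(\sigma)$. So we may assume that $\psi$ vanishes at the common starting point. Then $|I(\sigma)|\le V_\sigma(\phi)V_\sigma(\psi)$, and likewise for $\tau$. ∎

**Lemma 7.2.** *If $\mathcal C_1\prec\mathcal C_2\prec\mathcal C_3$, then $J_z(\mathcal C_1,\mathcal C_2,\mathcal C_3)>0$ for some $z$.*

*Proof.* Put $\phi=\phi_{\mathcal C_1,\mathcal C_2}$ and $\psi=\phi_{\mathcal C_2,\mathcal C_3}$. By (7.1), along $\gamma^{0,\mathcal C_2}$ the function $\phi$ is nondecreasing and $\psi$ is nonincreasing. Neither is constant there, because this path belongs to neither $\mathcal C_1$ nor $\mathcal C_3$. So there is $q\ge0$ with $\phi(q)>\phi(0)$ and $\psi(q)<\psi(0)$.

The pair $\phi'=\mathbb 1\{\phi>\phi(0)\}$, $\psi'=\mathbb 1\{\psi>\psi(q)\}$ is also compatible. Let $\sigma$ go from $0$ to $q$ first up and then right. Let $\tau$ go first right and then up.

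On the vertical side of $\sigma$ we have $\phi'=0$, and on its horizontal side $\psi'=0$. So $I(\sigma)=0$ for the pair $(\phi',\psi')$. On the horizontal side of $\tau$ we have $\psi'=1$ while $\phi'$ rises from $0$ to $1$, and on its vertical side $\phi'=1$. So $I(\tau)=1$.

By Lemma 7.1, $J_z(\phi',\psi')>0$ for some $z$. At this site $J_z(\phi,\psi)>0$ as well. ∎

**Lemma 7.3.** *Let $\mathcal C^-\preceq\mathcal C^+$, $\Phi=\phi_{\mathcal C^-,\mathcal C^+}$ and $a>0$. Let $Z$ be the number of sites $z\in S(\sigma,\tau)$ for which there are classes $\mathcal C^-\preceq\mathcal C_1\prec\mathcal C_2\prec\mathcal C_3\preceq\mathcal C^+$ with $J_z(\mathcal C_1,\mathcal C_2,\mathcal C_3)>a$. Then*

$$aZ\le V_\sigma(\Phi)^2+V_\tau(\Phi)^2.$$

*Proof.* Choose one triple for each such $z$. List all the chosen classes, together with $\mathcal C^\pm$, in increasing order. Let $\phi_1,\dots,\phi_k$ be the functions associated with consecutive classes in this list, so that $\sum_i\phi_i=\Phi$.

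By bilinearity and nonnegativity, $\sum_{i<j}J_z(\phi_i,\phi_j)>a$ at each of the $Z$ sites. Sum over $z$ and apply Lemma 7.1 to each pair $i<j$. On any given step the increments of all the $\phi_i$ have the same sign. Hence $\sum_iV_\sigma(\phi_i)=V_\sigma(\Phi)$, and likewise for $\tau$. The bound follows. ∎

### 7.3. No intermediate classes

**Proposition 7.4.** *Almost surely, there is no direction $\xi$ and no class $\mathcal C$ with $\mathcal C^{\xi-}\prec\mathcal C\prec\mathcal C^{\xi+}$.*

*Proof.* For a Borel set $A$ of directions and $a>0$, let $E_z(A)$ be the event that there are $\xi\in A$ and a class $\mathcal C$ with $\mathcal C^{\xi-}\prec\mathcal C\prec\mathcal C^{\xi+}$ and $J_z(\mathcal C^{\xi-},\mathcal C,\mathcal C^{\xi+})>a$.

This event is the projection of a Borel condition on the environment, a direction and a path. It is therefore measurable after completion. Its probability does not depend on $z$. By Lemma 7.2 and countable unions, it suffices to show that $\mathbb P(E_0(A))=0$ in the two cases below.

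Put $s(\xi\pm)=\nabla g(\xi\pm)\cdot(e_2-e_1)$. This is a nondecreasing function of the label.

**Case 1: $A=\mathcal D\,\cap\,]\zeta,\eta[$ with $\zeta\prec\eta$ in $\operatorname{ri}\mathcal U$.** For $h\in(0,1)$ and $k\in\mathbb Z$, the set

$$\{\xi\in\,]\zeta,\eta[\ :\ kh<s(\xi-)\le s(\xi+)<(k+2)h\}$$

is either empty or an open interval $]\zeta_k,\eta_k[$ with $s(\eta_k-)-s(\zeta_k+)\le2h$. At most $C/h$ of these sets are nonempty, and they cover $A$. If $\xi\in\,]\zeta_k,\eta_k[$, then $\mathcal C^{\zeta_k+}\preceq\mathcal C^{\xi-}\preceq\mathcal C^{\xi+}\preceq\mathcal C^{\eta_k-}$.

Let $\sigma$ and $\tau$ be the two boundary paths of the square $[0,n]^2$ from $0$ to $n\mathbf 1$. Let $\Phi_k$ be the function associated with $\mathcal C^{\zeta_k+}$ and $\mathcal C^{\eta_k-}$. It is monotone on each side of the square. So (B4) shows that, almost surely, $V_\sigma(\Phi_k)$ and $V_\tau(\Phi_k)$ are both at most $2hn+o(n)$.

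Apply Lemma 7.3 for each $k$ and add the results. Almost surely,

$$\limsup_{n\to\infty}\,n^{-2}\,\#\{z\in[1,n]^2:E_z(A)\text{ occurs}\}\le\frac Ch\cdot\frac{8h^2}{a}.$$

Let $h\to0$ along a sequence. Bounded convergence gives $\mathbb P(E_0(A))=0$.

**Case 2: $A=\{\xi\}$ with $\xi\notin\mathcal D$.** Let $\Phi$ be the function associated with $\mathcal C^{\xi-}$ and $\mathcal C^{\xi+}$, and put $d=s(\xi+)-s(\xi-)$. By (B1) and (B3), the expected variations of $\Phi$ over one horizontal step and one vertical step add up to $d$.

Along geodesics in direction $\xi$ the variation is much smaller. On a step from $x$ to $x'$, both $B^{\xi-}(x,x')$ and $B^{\xi+}(x,x')$ are at least $\omega_x$. Their absolute difference is therefore at most their sum minus $2\omega_x$. Summing along $\gamma^{0,q}$ gives

$$\mathbb E\,V_{\gamma^{0,q}}(\Phi)\le\bigl(\nabla g(\xi-)+\nabla g(\xi+)\bigr)\cdot q-2\,\mathbb E\,G(0,q).$$

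Take $q=\lfloor t\xi\rfloor$ and let $t\to\infty$. The shape theorem and Fatou's lemma give $\liminf t^{-1}\mathbb E G(0,q)\ge g(\xi)$. Fatou's lemma applies because $G(0,q)$ is at least the weight of a fixed path, and these weights divided by $t$ are uniformly integrable. Since $\nabla g(\xi\pm)\cdot\xi=g(\xi)$, the expected variation is $o(t)$.

Given $M\in\mathbb N$, we can therefore fix $q\ge0$ with $L=\ell(q)\ge1$ and $\mathbb E V_{\gamma^{0,q}}(\Phi)\le L/M$. Define two paths from $0$ to $2L\mathbf 1+Mq$.

- The path $\sigma$ takes $2L$ steps up, follows the geodesics between the successive points $2Le_2+jq$ for $0\le j\le M$, and takes $2L$ steps right.
- The path $\tau$ takes $2L$ steps right, follows the geodesics between the successive points $2Le_1+jq$ for $0\le j\le M$, and takes $2L$ steps up.

By stationarity, $\mathbb EV_\sigma(\Phi)$ and $\mathbb EV_\tau(\Phi)$ are at most $(2d+1)L$.

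Let $0\le j<M$ and $q_1=q\cdot e_1$. On the levels from $2L+jL$ to $2L+(j+1)L$, the first coordinate of $\sigma$ is at most $(j+1)q_1$, while that of $\tau$ is at least $(j+1)q_1+L$. Hence $\sigma\preceq\tau$, and $S(\sigma,\tau)$ contains a deterministic set of $ML^2$ sites.

Let $Z\le ML^2$ be the number of sites $z$ in this set for which $E_z(A)$ occurs. By Lemma 7.3,

$$\frac{\sqrt a\,Z}{L\sqrt M}\le\sqrt{aZ}\le V_\sigma(\Phi)+V_\tau(\Phi).$$

Taking expectations gives $\mathbb P(E_0(A))\le(4d+2)/\sqrt{aM}$. Let $M\to\infty$. ∎

*Proof of Theorem 3.2.* Let $\pi$ be a nontrivial semi-infinite geodesic from $x$, and put

$$\xi=\sup\{\zeta:\gamma^{x,\zeta-}\preceq\pi\}.$$

By Lemma 6.1(a) and (B3), $\xi\in\operatorname{ri}\mathcal U$. Any two geodesics from $x$ are ordered. Thus $\gamma^{x,\zeta-}\preceq\pi\preceq\gamma^{x,\eta-}$ whenever $\zeta\prec\xi\prec\eta$. One-sided limits give $\gamma^{x,\xi-}\preceq\pi\preceq\gamma^{x,\xi+}$. By Proposition 7.4 and Corollary 6.4, $\pi$ is one of these two paths. This proves (a).

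By Theorem 3.1, every point in the support of a Busemann measure is an atom. This gives the first equality in (b). The rest of (b) and part (c) follow from Theorems 3.1 and 2.1. ∎

*Proof of Theorem 3.3.* Let $v_n$ be as in (b), and let $\pi$ be a subsequential limit of $\gamma^{x,v_n}$. Then $\pi$ is a semi-infinite geodesic.

Take $\zeta\prec\underline\xi$. The segment $\mathcal U_{\zeta-}$ lies strictly to the left of $\underline\xi$. Otherwise $g$ would be linear on $[\zeta,\underline\xi]$, and regularity of $\xi$ would force $\zeta\in\mathcal U_\xi$. So $\gamma_n^{x,\zeta-}\prec v_n$ for large $n$, and therefore $\gamma^{x,\zeta-}\preceq\pi$.

Let $\zeta\nearrow\underline\xi$. Regularity gives $\nabla g(\underline\xi-)=\nabla g(\xi-)$, so (B1) and (B3) yield $\gamma^{x,\xi-}\preceq\pi$. Symmetrically, $\pi\preceq\gamma^{x,\xi+}$. By Proposition 7.4, $\pi\in\{\gamma^{x,\xi-},\gamma^{x,\xi+}\}$.

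Taking $v_n$ along a $\mathcal U_\xi$-directed geodesic proves (a). If $\xi\notin\mathcal V^\omega$, the two possible limits coincide, which gives the first claim in (b).

If $\xi\in\mathcal V^\omega$, both possible limits pass through $z$. So $\gamma^{x,v_n}$ passes through $z$ for all large $n$. Its step at $z$ is $e_2$ when $v_n$ is to the left of the competition interface from $z$, and $e_1$ when $v_n$ is to the right. This step distinguishes the two limits. ∎

## Appendix A. An auxiliary lemma

The following is a quantitative form of a standard greedy path estimate; compare [CGGK93, Mar04].

**Lemma A.1.** *Let $p>2$, and let $\{X_x\}$ be i.i.d. with $\mathbb E|X_0|^p\le A$. There is $\delta=\delta(p)>0$ with the following property. For each $\beta>0$ there are constants $M$ and $C$, depending only on $A,p,\beta$, such that with probability at least $1-CN^{-\delta}$,*

$$\sum_{x\in\pi}(|X_x|-M)^+\le\beta N\quad\text{for every up-right path }\pi\text{ in }\Lambda_N.$$

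*Proof.* Fix $b\in(2/p,1)$. Outside an event of probability $CN^{2-bp}$, we have $|X_x|\le N^b$ throughout $\Lambda_N$. Put $p_j=A2^{-jp}$, so that $\mathbb P(|X_0|>2^j)\le p_j$.

A set of $k$ sites on an up-right path in $\Lambda_N$ is specified by two nondecreasing sequences of coordinates, and $k\le4N+1$. The number of such sets is therefore at most $\binom{2N+k}{k}^2\le(7eN/k)^{2k}$.

Take $k_j=\lceil7e^2N\sqrt{p_j}+\log N\rceil$. The probability that some path contains $k_j$ sites with $|X_x|>2^j$ is at most

$$\bigl(7eN\sqrt{p_j}/k_j\bigr)^{2k_j}\le e^{-2k_j}\le N^{-2}.$$

Exclude these events for all $j\ge0$ with $2^j\le N^b$. For $M=2^J$, every path then satisfies

$$\sum_{x\in\pi}(|X_x|-M)^+\le\sum_{j\ge J,\ 2^j\le N^b}2^jk_j\le C'N2^{-J(p/2-1)}+2N^b(\log N+1),$$

where $C'$ depends only on $A$ and $p$. The right side is at most $\beta N$ once $J$ and then $N$ are large. ∎
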